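\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{Rem}[Def]{Remark}
\theoremstyle{plain}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}

\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\P{\mathcal{P}}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title{TQFT's and finite type invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which finite type invariants of integral homology $3$-spheres are partition functions of a finite-dimensional, $\Z/2$-graded Topological Quantum Field Theory (TQFT) defined on all oriented $3$-dimensional cobordisms. In characteristic zero they are exactly the polynomials in the primitive coefficients of degree at least two of the LMO invariant. No non-constant function of the Casson invariant is a partition function, over any field, but every finite type invariant becomes one when the cobordisms carry $p_1$-structures.
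\end{abstract}

\section{Introduction}
\label{Intro}

The Casson invariant $\lambda$ of homology spheres is one of the examples that Atiyah proposed when he formulated the axioms of Topological Quantum Field Theory (TQFT) \cite{Ati89}. It later turned out to be the simplest of Ohtsuki's finite type invariants \cite{Oht}, all of which are contained in the invariant of Le, Murakami and Ohtsuki \cite{LMO,Le}. There have been several attempts to bring these invariants within Atiyah's framework. Murakami and Ohtsuki \cite{MO} extended the LMO invariant to manifolds with boundary, and proved a modified form of the axioms. Cheptea and Le \cite{CL}, and Cheptea, Habiro and Massuyeau \cite{CHM}, obtained functors on categories of cobordisms between connected surfaces, subject to homological restrictions. Roberts and Willerton \cite{RW} outlined a theory attached to a holomorphic symplectic manifold, again with modified axioms. To our knowledge it has remained undecided which finite type invariants, and whether $\lambda$ in particular, come from a TQFT in the original sense: with finite-dimensional state spaces, on all oriented cobordisms, and without anomaly. The purpose of this article is to decide this, with $\Z/2$-graded state spaces allowed, as they are in \cite{Ati89}.

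In characteristic zero the finite type invariants form a polynomial algebra $k[\lambda,v_2,v_3,\dots]$, where the $v_j$ are the coefficients of degree at least two in the logarithm of the LMO invariant. We show that those which come from a TQFT form precisely the subalgebra $k[v_2,v_3,\dots]$ (Theorem \ref{corr}). Over any field, no non-constant function of $\lambda$ comes from a TQFT, which rules out the Rochlin invariant too (Theorem \ref{casson}). The only obstruction is the signature anomaly: with $p_1$-structures every finite type invariant is realized, including $\lambda$ (Theorem \ref{exist}). The same method shows that the Reshetikhin--Turaev invariant of homology spheres comes from a TQFT, up to a constant factor, exactly when the central charge is an integer (Theorem \ref{RT}).

Our negative results have several relatives. The connection between $\lambda$ and the signature cocycle goes back to Morita \cite{Mor}, and Pitsch and Riba \cite{PR} disproved a conjectured extension of $\lambda$ modulo $p$ to rational homology spheres. Gilmer and Wang \cite{GW} showed that the universal construction, applied to the Witten--Reshetikhin--Turaev invariants of all closed manifolds with no extra structure, fails to be finite-dimensional. Here values are prescribed on homology spheres alone, and the rest of the theory is arbitrary. In higher dimensions, Gripaios and Randal-Williams \cite{GRW} proved that TQFT's do not detect the Milnor sphere, and Theorem \ref{casson} can be viewed as a $3$-dimensional counterpart, with a different proof. Our positive results start from the universal construction of Blanchet, Habegger, Masbaum and Vogel \cite{BHMV}, which is not monoidal in general. We repair it with a Frobenius algebra whose handle element vanishes, of a kind that occurs in the work of Khovanov, Ostrik and Kononov \cite{KOK} on $2$-dimensional theories.

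Section \ref{Prel} collects the definitions and the results that we quote. In section \ref{SecCasson} we find a constraint on every TQFT and apply it to the Casson and Reshetikhin--Turaev invariants. In section \ref{SecFT} we construct TQFT's and prove the classification. We close in section \ref{Comm} with the questions that our methods leave open.

\section{Preliminaries}
\label{Prel}

Manifolds are smooth, compact and oriented, and a homology sphere is an integral homology $3$-sphere. We write $|H_1(M)|$ for the order of $H_1(M;\Z)$, taken to be $0$ when this group is infinite.

\begin{Def}
A TQFT over a field $k$ is a symmetric monoidal functor $Z$ from the category of closed surfaces and $3$-dimensional cobordisms to the category of finite-dimensional $\Z/2$-graded $k$-vector spaces and even maps, with the usual sign rule. A $k$-valued invariant $f$ of homology spheres \emph{comes from} $Z$ if $Z(Y)=f(Y)$ for every homology sphere $Y$.
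\end{Def}

Ungraded theories are included as a special case. For each surface $F$ a TQFT gives a linear representation $\rho$ of the mapping class group on $Z(F)$. We call a TQFT over $\C$ unitary if these representations preserve positive definite Hermitian forms.

A $p_1$-TQFT is defined in the same way, for surfaces and cobordisms with $p_1$-structure. We use the following facts about these structures \cite[Appendix B]{BHMV}. A $p_1$-structure on the boundary of a connected $3$-manifold extends over the manifold, and the extensions form a torsor under $\Z$, which acts by changing the structure in a ball. A $p_1$-structure also extends over the trace of a surgery on a framed link. For a structure $\alpha$ on a closed connected manifold $M=\partial W$, the integer
\[
\sigma(\alpha)=3\sgn(W)-\langle p_1(W,\alpha),[W]\rangle
\]
is independent of $W$, and identifies the torsor with $\Z$. The structure with $\sigma(\alpha)=0$ is the canonical one \cite{Ati90}.

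We now recall the LMO invariant, with coefficients in a field $k$ of characteristic zero. Let $\A$ be the algebra of closed trivalent Jacobi diagrams, modulo the AS and IHX relations, graded by half the number of vertices. It is a polynomial algebra on the span of the connected diagrams, and its degree one part is spanned by the theta graph $\theta$. Let $\A_n$ be its quotient by all degrees greater than $n$.

Let $\K$ be the framed Kontsevich integral, which is a functor on parenthesized framed oriented tangles \cite{LM}. For a link $L$, the series $\check\K(L)$ is obtained from $\K(L)$ by inserting on each component the value $\nu$ of the unknot. The map $\iota_n$ of \cite{LMO} is defined on a diagram by a local rule. Each solid circle with $m$ legs is replaced by a fixed linear combination of graphs with $m$ legs and $m-2n$ trivalent vertices (zero if $m<2n$), and each resulting loop without vertices is replaced by the factor $-2n$. Thus the degree drops by $n$ for each solid circle removed. We put
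\[
\langle L\rangle_n=\iota_n\check\K(L)\in\A_n .
\]
Let $U_\pm$ be the unknot with framing $\pm1$, and let $\sigma_\pm$ be the numbers of positive and negative eigenvalues of the linking matrix of $L$. We will need four known results.
\begin{itemize}
\item[L1)] If $M$ is obtained from $S^3$ by surgery on $L$, then
\[
\Omega_n(M)=\langle L\rangle_n\,\langle U_+\rangle_n^{-\sigma_+}\langle U_-\rangle_n^{-\sigma_-}
\]
depends only on $M$. It is multiplicative under connected sum, and its constant term is $|H_1(M)|^n$ \cite{LMO}.
\item[L2)] There is an element $\gamma\in\A_n$, with constant term $1$ and no term of degree one, such that
\[
\langle U_\pm\rangle_n=(\mp1)^n\,\gamma\,e^{\mp\theta/16}.
\]
This is Bar-Natan and Lawrence's evaluation of the formal Gaussian integrals of $U_\pm$ \cite{BL}, combined with the comparison of such integrals with $\iota_n$ in \cite{BGRT}.
\item[L3)] For a homology sphere $Y$, the elements $\Omega_n(Y)$ are the truncations of a single series $\exp\omega(Y)$, where $\omega(Y)$ is a series of connected diagrams. The coefficient of $\theta$ in $\omega(Y)$ is $\lambda(Y)/2$ \cite{LMO}. (This fixes our sign convention for $\lambda$.)
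\item[L4)] The map $\Phi\mapsto\Phi\circ\Omega_n$ is an isomorphism from the dual space $\A_n^*$ onto the space of finite type invariants of homology spheres of order at most $3n$ \cite{Le,GO}. In particular the elements $\Omega_n(Y)$ span $\A_n$.
\end{itemize}
Choose a homogeneous basis $\theta,e_2,e_3,\dots$ for the span of the connected diagrams, and write
\begin{equation}
\omega(Y)=\tfrac12\lambda(Y)\,\theta+\sum_{j\geq2}v_j(Y)\,e_j .
\label{vj}
\end{equation}
By L3) and L4), the algebra of finite type invariants is the polynomial algebra $k[\lambda,v_2,v_3,\dots]$. The subalgebra $k[v_2,v_3,\dots]$ consists of the invariants $\Phi\circ\Omega_n$ for which $\Phi$ vanishes on $\theta\A_n$.

\section{TQFT's and the Casson invariant}
\label{SecCasson}

We begin with the behaviour of an arbitrary TQFT under powers of Dehn twists. The twist along a curve $c$ will be denoted $t_c$.

\begin{Prop}
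Let $Z$ be a TQFT over $k$. Let $c_1,\dots,c_r$ be simple closed curves on a closed connected surface $F$, such that each $F\setminus c_i$ has a component of genus at least three. Then there is an integer $N\geq1$ with the following property. Suppose that $F$ separates a closed connected manifold $M$, and for $x\in\Z^r$ let $M_x$ be obtained by cutting along $F$ and regluing by $t_{c_1}^{x_1}\cdots t_{c_r}^{x_r}$. Then on each coset of $N\Z^r$ the function $x\mapsto Z(M_x)$ is
\begin{itemize}
\item[\rm a)] a polynomial, if $k$ has characteristic zero,
\item[\rm b)] constant, if $k$ has positive characteristic or $Z$ is unitary.
\end{itemize}
\label{twists}
\end{Prop}

\begin{proof}
The eigenvalues of $\rho(t_{c_i})$ are roots of unity. This is known \cite{Bri,But}, and we recall the argument. Cut $F$ along $c_i$, and take a component of genus at least three. Its mapping class group is perfect \cite{Kor}. The image $G$ of this group in the mapping class group of $F$ contains $t_{c_i}$ and commutes with it. Over an algebraic closure of $k$, each generalized eigenspace of $\rho(t_{c_i})$ is therefore preserved by $G$, which acts on it with determinant $1$. If the eigenspace has dimension $d$, its eigenvalue $\zeta$ satisfies $\zeta^d=1$.

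Choose $N$ so that every $\rho(t_{c_i})^N$ is unipotent. The two sides of $F$ give a vector $a$ and a covector $b$ with
\[
Z(M_x)=b\bigl(\rho(t_{c_1})^{x_1}\cdots\rho(t_{c_r})^{x_r}a\bigr).
\]
The binomial theorem now gives a). In the cases of b) a unipotent operator $\rho(t_{c_i})^N$ has finite order, and we replace $N$ by a suitable multiple.
\end{proof}

We will apply this to one particular family of manifolds. Let $P$ be a disc with four holes. For each of the ten subsets $s\subset\{1,2,3,4\}$ with one or two elements, choose a simple closed curve $c_s\subset P$ which encloses exactly the holes in $s$. Let $\beta_s$ be the framed pure braid on four strands given by a full positive twist of the disc bounded by $c_s$. Order the ten subsets in any way. For $x\in\Z^{10}$, let $L(x)$ be the closure of $\prod_s\beta_s^{x_s}$, and let $M(x)$ be the result of surgery on $L(x)$. The linking matrix of $L(x)$ is
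\[
A(x)=\sum_s x_s\,\mathbf 1_s\mathbf 1_s^{T},
\]
where $\mathbf 1_s\in\Z^4$ is the indicator vector of $s$. The map $x\mapsto A(x)$ is an isomorphism from $\Z^{10}$ onto the group of symmetric integer $4\times4$ matrices. Let $x^-$ be the point with $A(x^-)=-I$. Then $L(x^-)$ is the unlink with all framings $-1$, and $M(x^-)=S^3$.

The family has two properties.
\begin{itemize}
\item[M1)] For any closed connected $M$, Proposition \ref{twists} applies to $x\mapsto Z(M\#M(x))$, with an integer $N$ independent of $M$.
\item[M2)] For each $n$, the element $\langle L(x)\rangle_n$ is a polynomial in $x$, with rational coefficients.
\end{itemize}
For M1), note that $M(0)=\#^4(S^1\times S^2)$ is the open book with page $P$ and trivial monodromy. By Rolfsen twists, $M(x)$ is obtained from it by surgeries, with coefficients $-1/x_s$, on copies of the $c_s$ in successive pages. The union of two pages is a Heegaard surface $F$ of genus four, and the surgeries amount to regluing along $F$ by the product of the $t_{c_s}^{x_s}$. Each $c_s$ is non-separating in $F$, so its complement has genus three. The connected sum with $M$ can be made away from $F$. For M2), fix a parenthesization of the strands. Then $\K(\beta_s)$ has constant term $1$, so $\K(\beta_s^{x_s})=\exp(x_s\log\K(\beta_s))$ is polynomial in $x_s$ in each degree. Closing the braid, inserting $\nu$ and applying $\iota_n$ are linear operations.

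For $N\geq1$ put
\[
\P_N=\{x\in\Z^{10} : x\equiv x^- \bmod N,\ A(x)\text{ is positive definite},\ \det A(x)=1\}.
\]
For $x\in\P_N$ the manifold $M(x)$ is a homology sphere, and its linking matrix has signature $4$, whereas that of $L(x^-)$ has signature $-4$. The next Lemma says that neither congruences nor polynomials can see the difference.

\begin{Lem}
The set $\P_N$ is non-empty. If a polynomial in $x$, over a field of characteristic zero, vanishes on $\P_N$, then it vanishes at $x^-$.
\label{dense}
\end{Lem}

\begin{proof}
We may assume $N\geq2$, and we identify $x$ with $A(x)$. Write $N-1$ as a sum of four squares, and let $Q$ be the matrix of left multiplication by the corresponding integer quaternion. Then $Q^TQ=(N-1)I$ and $\det Q=(N-1)^2\equiv1 \bmod N$. Since $SL_4(\Z)\to SL_4(\Z/N)$ is onto, there is $g\in SL_4(\Z)$ with $g\equiv Q\bmod N$. The matrix $g^Tg$ lies in $\P_N$.

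So does $h^Tg^Tgh$, for every $h\in SL_4(\Z)$ congruent to $I$ modulo $N$. These $h$ form a group which contains infinitely many elements of each root subgroup, and hence is Zariski dense in $SL_4$. A polynomial vanishing on $\P_N$ therefore vanishes at $h^Tg^Tgh$ for every $h$ of determinant $1$ over the algebraic closure. Taking $h=\sqrt{-1}\,g^{-1}$ gives $-I$.
\end{proof}

\begin{Lem}
Let $Z$ be a TQFT over a field of characteristic zero, $Y$ a homology sphere and $q$ a polynomial. If, for some $N$, we have $Z(Y\#M(x))=q(x)$ for all $x\in\P_N$, then $Z(Y)=q(x^-)$.
\label{limit}
\end{Lem}

\begin{proof}
By M1), after replacing $N$ by a multiple, $Z(Y\#M(x))$ is given by a polynomial on $x^-+N\Z^{10}$. Its value at $x^-$ is $Z(Y)$. Apply Lemma \ref{dense} to its difference with $q$.
\end{proof}

\begin{Thm}
Let $Z$ be a TQFT over any field $k$.
\begin{itemize}
\item[\rm 1)] If $f:\Z\to k$ is a function such that $f\circ\lambda$ comes from $Z$, then $f$ is constant.
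\item[\rm 2)] If $k$ has positive characteristic or $Z$ is unitary, then for every $m\geq1$ there is a homology sphere $Y$ with $\lambda(Y)\equiv1\bmod m$, such that $Z(M\#Y)=Z(M)$ for all closed connected $M$.
\end{itemize}
\label{casson}
\end{Thm}

\begin{proof}
Work for a moment with rational coefficients, and let $p(x)$ be twice the coefficient of $\theta$ in $\langle L(x)\rangle_1\langle U_+\rangle_1^{-4}$. By M2) it is a rational polynomial, and by L1) and L3),
\begin{equation}
\lambda(M(x))=p(x)\qquad\text{for } x\in\P_1 .
\label{lambdap}
\end{equation}
On the other hand, L2) gives, for every $n$,
\begin{equation}
\langle L(x^-)\rangle_n\langle U_+\rangle_n^{-4}=\langle U_-\rangle_n^4\langle U_+\rangle_n^{-4}=e^{\theta/2},
\label{jump}
\end{equation}
so that $p(x^-)=1$. Hence, if $N$ is divisible by $m$ times a common denominator of the coefficients of $p$,
\begin{equation}
\lambda(M(x))\equiv1\bmod m\qquad\text{for } x\in\P_N .
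\label{lambdamod}
\end{equation}

To prove 2), choose such an $N$ for which M1) also holds, take any $x\in\P_N$, and put $Y=M(x)$. By Proposition \ref{twists} b), $Z(M\#Y)=Z(M\#M(x^-))=Z(M)$.

To prove 1), consider the surgeries with coefficient $1/j$ on a trefoil. Their Casson invariants are $j$, up to an overall sign. Double the fibre surface of the trefoil to get a Heegaard surface of genus two, and stabilize it twice on one side of the knot. The surgeries are then given by powers of the twist along a curve bounding a subsurface of genus three. By Proposition \ref{twists} there is an $m$ such that $f$ agrees, on the class of each $j$ modulo $m$, with a polynomial $f_j$. In positive characteristic these polynomials are constant.

Fix $j$, and a homology sphere $Y_j$ with $\lambda(Y_j)=j$. In positive characteristic take $Y$ as in 2). Since $\lambda$ is additive,
\[
f(j)=Z(Y_j)=Z(Y_j\#Y)=f(j+\lambda(Y))=f(j+1).
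\]
In characteristic zero, equations (\ref{lambdap}) and (\ref{lambdamod}) give
\[
Z(Y_j\#M(x))=f_{j+1}(j+p(x))\qquad\text{for } x\in\P_N,
\]
and Lemma \ref{limit} yields $f(j)=f_{j+1}(j+1)=f(j+1)$. In both cases $f$ is constant.
\end{proof}

\begin{Rem}
The Rochlin invariant is $\lambda$ modulo $2$. So in case 2) there is a homology sphere with non-zero Rochlin invariant which $Z$ cannot tell from $S^3$, even as a connected summand. The principle behind 2), that a TQFT whose Dehn twists have finite order is blind to suitable powers of them, is also used by Belletti and Detcherry \cite{BD}.
\end{Rem}

Lemma \ref{limit} applies to quantum invariants as well. Let $\mathcal C$ be a modular fusion category over $\C$, with simple objects of dimensions $d_i$ and twists $\vartheta_i$. Let $J(L)$ be the invariant of a framed link whose components all carry the Kirby colour, and let $\Delta_\pm=J(U_\pm)=\sum_i\vartheta_i^{\pm1}d_i^2$. The Reshetikhin--Turaev invariant of a homology sphere obtained by surgery on $L$ is
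\[
\tau_{\mathcal C}=J(L)\,\Delta_+^{-\sigma_+}\Delta_-^{-\sigma_-},
\]
see \cite{Tur}. The central charge $c$ is determined modulo $4$ by $\Delta_+/\Delta_-=e^{2\pi ic/4}$.

\begin{Thm}
Some non-zero constant multiple of $\tau_{\mathcal C}$ comes from a TQFT over $\C$ if and only if $c$ is an integer.
\label{RT}
\end{Thm}

\begin{proof}
Suppose that $a\tau_{\mathcal C}$ comes from $Z$, with $a\neq0$. For any colouring of the strands, the braid $\beta_s$ acts as a conjugate of the twist of the tensor product of the colours in $s$, tensored with an identity. The $\vartheta_i$ are roots of unity \cite{Vaf} and $\mathcal C$ is semisimple, so these operators have a common finite order $N$. For $x\in\P_N$ we get $J(L(x))=J(L(x^-))=\Delta_-^4$, and so $Z(M(x))=a\Delta_-^4/\Delta_+^4$. Lemma \ref{limit}, with $Y=S^3$, gives $\Delta_-^4=\Delta_+^4$. Thus $c\in\Z$.

For the converse, let $\mathcal S$ be the semion category, which has two simple objects of dimension $1$, with twists $1$ and $i$. Its Gauss sums are $1\pm i$. On a link with $\ell$ components and linking matrix $A$ it takes the value $\sum_{v\in(\Z/2)^\ell}i^{v^TAv}$. A unimodular $A$ becomes diagonalizable over $\Z$ after adding blocks $(1)$ and $(-1)$, so $\tau_{\mathcal S}=1$ on homology spheres. If $c\in\Z$, then for some $j\geq0$ the category $\mathcal C\boxtimes\mathcal S^{\boxtimes j}$ has equal Gauss sums $D$. Using $D$ as the square root of the global dimension, its Reshetikhin--Turaev theory has no anomaly \cite[Chapter IV]{Tur}. This theory takes the value $D^{-1}\tau_{\mathcal C}$ on homology spheres.
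\end{proof}

For $SU(2)$ at level $l\geq1$ we have $c=3l/(l+2)$, so the condition holds only for $l=1$ and $l=4$.

\section{TQFT's and finite type invariants}
\label{SecFT}

We turn to the construction of TQFT's. In this section $k$ has characteristic zero. By a \emph{filling} of a closed connected surface $F$ we mean a connected $3$-manifold with an identification of its boundary with $F$. Definition \ref{finrank} and Theorem \ref{extend} may be read either for oriented manifolds, or for manifolds with $p_1$-structure. In the second case all identifications respect the structures.

\begin{Def}
A $k$-valued invariant $I$ of closed connected $3$-manifolds has \emph{finite rank} if, for every closed connected surface $F$, the matrix
\[
(X,X')\longmapsto I(X\cup_FX'),
\]
indexed by the fillings $X$ of $F$ and the fillings $X'$ of $-F$, has finite rank.
\label{finrank}
\end{Def}

The partition function of a TQFT has finite rank. For the converse one must normally also control gluings along non-separating surfaces. The next theorem disposes of these all at once.

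\begin{Thm}
Suppose that $I$ has finite rank, and that $I(M)=0$ whenever $b_1(M)>0$. Then there is a TQFT (respectively a $p_1$-TQFT) with $Z(M)=I(M)$ for all closed connected $M$.
\label{extend}
\end{Thm}

\begin{proof}
For connected $F$, let $V(F)$ be the vector space spanned by the fillings of $F$, modulo the kernel of the pairing given by $I$. This is the universal construction of \cite{BHMV}, restricted to connected manifolds. By hypothesis $V(F)$ is finite-dimensional, and the pairing identifies $V(-F)$ with its dual. We regard these spaces as even.

For a connected manifold $W$ with boundary components $F_1,\dots,F_r$, define $V(W)\in V(F_1)\otimes\cdots\otimes V(F_r)$ by
\[
\langle V(W),X_1'\otimes\cdots\otimes X_r'\rangle=I(W\cup X_1'\cup\cdots\cup X_r'),
\]
where $X_i'$ is a filling of $-F_i$. The right-hand side descends to $V(-F_i)$ in each variable, because $W$ together with the other $X_j'$ is a filling of $F_i$. If $r=1$ then $V(W)$ is the class of $W$, and if $r=0$ it is $I(W)$. These tensors have three properties.
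\begin{itemize}
\item[i)] $V(F\times[0,1])$ corresponds to the identity map of $V(F)$.
\item[ii)] If $W$ is obtained by gluing two connected manifolds $W_1$ and $W_2$ along a single boundary component $F$, then $V(W)$ is the contraction of $V(W_1)\otimes V(W_2)$ along $F$.
\item[iii)] If $W$ contains a non-separating closed connected surface, then $V(W)=0$.
\end{itemize}
Property i) restates the definition of the pairing. For ii), cap off all the other boundary components with fillings. This turns $V(W_1)$ and $V(W_2)$ into the classes of fillings $X$ and $X'$ of $F$ and $-F$, and both sides become $I(X\cup_FX')$. For iii), the surface is still non-separating after capping off, so the resulting closed manifold has $b_1>0$.

Extend $V$ to disconnected surfaces and manifolds by tensor products. Using the dualities, each cobordism $W$ from $F$ to $F'$ then gives a linear map $V(W):V(F)\to V(F')$. This assignment need not respect composition, and we correct it as follows.

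Let $\Lambda$ be the exterior algebra on two odd generators $\xi,\eta$, with the even linear form
\[
\epsilon(1)=\epsilon(\xi\eta)=1,\qquad\epsilon(\xi)=\epsilon(\eta)=0.
\]
The form $\epsilon(ab)$ is non-degenerate, so $\Lambda$ is a commutative Frobenius algebra in $\Z/2$-graded vector spaces. It defines a $2$-dimensional TQFT $E$ \cite{Kock}, with $E(S^2)=\epsilon(1)=1$. The handle element $h\in\Lambda$ is characterized by the property that $\epsilon(ha)$ is the supertrace of multiplication by $a$. This supertrace is zero for nilpotent $a$. It is also zero for $a=1$, since $\Lambda$ has dimension $(2|2)$. Hence $h=0$, and $E$ vanishes on every cobordism with a component of positive genus.

For a surface $F$, let $s(F)$ consist of one circle for each component of $F$. For a cobordism $W$ from $F$ to $F'$, let $s(W)$ be the cobordism from $s(F)$ to $s(F')$ with one component of genus zero for each component of $W$, bounded by the circles which correspond to its boundary components. Define
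\begin{equation}
Z(F)=V(F)\otimes E(s(F)),\qquad Z(W)=V(W)\otimes E(s(W)).
\label{defZ}
\end{equation}
This respects disjoint unions. By i), it also respects identities and permutations of components.

It remains to consider a composite $W_2\circ W_1$. Form the graph whose vertices are the components of $W_1$ and $W_2$, and whose edges are the components of the middle surface. If this graph is a forest, then $s(W_2\circ W_1)=s(W_2)\circ s(W_1)$, and repeated use of ii) gives $V(W_2\circ W_1)=V(W_2)\circ V(W_1)$. If it contains a cycle, then $s(W_2)\circ s(W_1)$ has a component of positive genus, so $Z(W_2)\circ Z(W_1)=0$. But in that case an edge of the cycle is a non-separating surface in a component of $W_2\circ W_1$, so $Z(W_2\circ W_1)=0$ by iii). Thus $Z$ is a symmetric monoidal functor. For closed connected $M$ we have $Z(M)=I(M)E(S^2)=I(M)$.
\end{proof}

We can now state the existence theorem. There is no loss in taking $n$ to be even, since a finite type invariant of order at most $3n$ also has order at most $3(n+1)$.

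\begin{Thm}
Let $n\geq2$ be even, and let $\Phi\in\A_n^*$.
\begin{itemize}
\item[\rm 1)] There is a $p_1$-TQFT whose value on each closed connected $(M,\alpha)$ is
\begin{equation}
I_\Phi(M,\alpha)=|H_1(M)|^n\,\Phi\bigl(\Omega_n(M)\,e^{-\sigma(\alpha)\theta/48}\bigr).
\label{IPhi}
\end{equation}
\item[\rm 2)] If $\Phi$ vanishes on $\theta\A_n$, there is a TQFT whose value on each closed connected $M$ is $|H_1(M)|^n\,\Phi(\Omega_n(M))$.
\end{itemize}
\label{exist}
\end{Thm}

In particular every finite type invariant is the partition function of a $p_1$-TQFT on homology spheres with their canonical structure. For the Casson invariant, the theory takes the value $\lambda(Y)-\sigma(\alpha)/24$ on $(Y,\alpha)$. We postpone the proof in order to establish a gluing formula for $\langle L\rangle_n$. The presentation of cobordisms by tangles that it uses is a standard one, see \cite{MO,CHM}.

\begin{Lem}
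Let $F$ be a closed connected surface of genus $g$. There are finite-dimensional vector spaces $T,T'$ and a bilinear map $B:T\times T'\to\A_n$ with the following property. To the fillings $X$ of $F$ and $X'$ of $-F$ one can assign vectors $u(X)\in T$, $u'(X')\in T'$ and integers $\ell(X)$, $\ell'(X')$, so that $X\cup_FX'$ is always given by surgery on a link $L$ with $\ell(X)+\ell'(X')$ components and
\[
\langle L\rangle_n=B\bigl(u(X),u'(X')\bigr).
\]
If $F$ and its fillings carry $p_1$-structures, one can also assign integers $d(X)$, $d'(X')$, so that the structure $\alpha$ on $X\cup_FX'$ satisfies
\[
\sigma(\alpha)=3(\sigma_+-\sigma_-)+d(X)+d'(X').
\]
\label{gluing}
\end{Lem}

\begin{proof}
Divide $S^3$ into a lower and an upper ball. Let $O$ be an unlink with $g$ components, symmetric under the reflection which exchanges the balls, and meeting each ball in $g$ standard arcs. Let $H$ and $H'$ be the exteriors of these arcs in the two balls. They are handlebodies of genus $g$. Identify $\partial H$ with $F$, and use the reflection to identify $\partial H'$ with $-F$. Then $H\cup_FH'$ is the result of surgery on $O$ with framing $0$.

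Every filling $X$ is obtained from $H$ by surgery on a framed link $L_X$ in its interior \cite{Rob}. Choose one such link for each $X$, and likewise a link $L_{X'}'\subset H'$ for each $X'$. Then $X\cup_FX'$ is given by surgery on
\[
L=L_X\cup O\cup L_{X'}'.
\]
Let $\ell(X)$ be the number of components of $L_X\cup O$, and $\ell'(X')$ that of $L_{X'}'$.

Orient all components, and fix a parenthesization of the $2g$ points where $O$ meets the middle sphere. Then $L$ is the composite of a lower tangle, which depends only on $X$, and an upper tangle, which depends only on $X'$. Take the Kontsevich integral of each tangle. Insert $\nu$ on all closed components, and also on the $g$ arcs of the lower tangle. The composite of the two resulting series is $\check\K(L)$.

Represent each homogeneous part of these two series by a finite linear combination of diagrams. Apply the local rule for $\iota_n$ to the circles of $L_X$ in the first series, and to the circles of $L_{X'}'$ in the second. This gives two series $\tilde u(X)$ and $\tilde u'(X')$ of diagrams on $g$ arcs, with finitely many terms in each degree. The element $\langle L\rangle_n$ is found by composing them and applying the local rule to the $g$ circles of $O$. Terms of degrees $e,e'\geq0$ contribute in degree $e+e'-ng$, so only those with $e,e'\leq n(g+1)$ matter. Let $T$ and $T'$ be the spaces freely spanned by the diagrams of degree at most $n(g+1)$ on the lower and upper arcs. They are finite-dimensional. Take $u$ and $u'$ to be the truncations of $\tilde u$ and $\tilde u'$, and $B$ to be composition followed by $\iota_n$.

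Now suppose that $p_1$-structures are present. Extend the structure of $F$ over $H$ and $H'$, once and for all, and let $\alpha_0$ be the resulting structure on $H\cup_FH'$. Extend these structures further over the traces of the surgeries on $L_X$ and $L_{X'}'$. This induces structures on $X$ and $X'$, which differ from the given ones by integers depending only on $X$ and only on $X'$ respectively. Let $\alpha_1$ be the induced structure on $X\cup_FX'$, and let $W_O$ and $W_L$ be the $4$-manifolds obtained by attaching $2$-handles to $D^4$ along $O$ and $L$. Since $W_L$ is the union of $W_O$ and the two traces, over which the structure extends,
\[
\langle p_1(W_L,\alpha_1),[W_L]\rangle=\langle p_1(W_O,\alpha_0),[W_O]\rangle .
\]
The right-hand side is a constant, and $\sgn(W_L)=\sigma_+-\sigma_-$. So $\sigma(\alpha_1)$ is $3(\sigma_+-\sigma_-)$ plus a constant, and the formula for $\sigma(\alpha)$ follows.
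\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Both invariants vanish when $b_1>0$. By Theorem \ref{extend} it suffices to show that they have finite rank.

Let $M=X\cup_FX'$, and take $L$ as in Lemma \ref{gluing}, with $\ell=\ell(X)+\ell'(X')$ components. Write $[\,\cdot\,]_0$ for the constant term. Since $n$ is even, the elements $\langle U_\pm\rangle_n$ have constant term $1$, so L1) gives $|H_1(M)|^n=[\langle L\rangle_n]_0$. If $b_1(M)=0$, then $\sigma_++\sigma_-=\ell$, and L2) gives
\begin{equation}
\Omega_n(M)=\langle L\rangle_n\,\gamma^{-\ell}\,e^{(\sigma_+-\sigma_-)\theta/16}.
\label{split}
\end{equation}

For 1), put
\[
a(X)=\gamma^{-\ell(X)}e^{-d(X)\theta/48},\qquad a'(X')=\gamma^{-\ell'(X')}e^{-d'(X')\theta/48}.
\]
When we substitute (\ref{split}) into (\ref{IPhi}), the terms containing $\sigma_+-\sigma_-$ cancel, and we obtain
\begin{equation}
I_\Phi(M,\alpha)=\bigl[B(u(X),u'(X'))\bigr]_0\cdot\Phi\bigl(B(u(X),u'(X'))\,a(X)\,a'(X')\bigr).
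\label{factor}
\end{equation}
This equation also holds if $b_1(M)>0$, since both sides are then zero. Its right-hand side is a fixed bilinear form, evaluated on the vectors
\[
u(X)\otimes u(X)\otimes a(X)\qquad\text{and}\qquad u'(X')\otimes u'(X')\otimes a'(X').
\]
These lie in finite-dimensional spaces, so $I_\Phi$ has finite rank.

For 2), the hypothesis on $\Phi$ allows us to drop the exponential factor in (\ref{split}). So the right-hand side of (\ref{factor}), with $a(X)=\gamma^{-\ell(X)}$ and $a'(X')=\gamma^{-\ell'(X')}$, equals $|H_1(M)|^n\Phi(\Omega_n(M))$, and the same conclusion follows.
\end{proof}

Putting this together with section \ref{SecCasson}, we obtain the classification.

\begin{Thm}
Over a field $k$ of characteristic zero, a finite type invariant of homology spheres comes from a TQFT if and only if it belongs to $k[v_2,v_3,\dots]$, where the $v_j$ are defined by (\ref{vj}).
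\label{corr}
\end{Thm}

\begin{proof}
By L4), write the invariant as $\Phi\circ\Omega_n$, with $n\geq2$ even. It belongs to $k[v_2,v_3,\dots]$ exactly when $\Phi$ vanishes on $\theta\A_n$. In that case it comes from a TQFT by Theorem \ref{exist}, since $|H_1(Y)|=1$ for a homology sphere.

Conversely, suppose that it comes from $Z$. Fix a homology sphere $Y$, and put
\[
q(x)=\Phi\bigl(\Omega_n(Y)\,\langle L(x)\rangle_n\,\langle U_+\rangle_n^{-4}\bigr).
\]
This is a polynomial by M2), and L1) gives $Z(Y\#M(x))=q(x)$ for $x\in\P_1$. By Lemma \ref{limit} and equation (\ref{jump}),
\[
\Phi(\Omega_n(Y))=Z(Y)=q(x^-)=\Phi\bigl(\Omega_n(Y)\,e^{\theta/2}\bigr).
\]
The elements $\Omega_n(Y)$ span $\A_n$, so $\Phi$ vanishes on $(e^{\theta/2}-1)\A_n$. As $e^{\theta/2}-1$ is $\theta$ times a unit, this ideal is $\theta\A_n$.
\end{proof}

\begin{Rem}
The definition of the subalgebra $k[v_2,v_3,\dots]$ uses the LMO invariant, but Theorem \ref{corr} characterizes it without reference to any universal invariant. For example, the finite type invariants which are additive under connected sum are the linear combinations of $\lambda$ and the $v_j$. For each such invariant $v$ there is thus exactly one constant $c(v)$ for which $v-c(v)\lambda$ comes from a TQFT. This constant plays the role of the central charge in Theorem \ref{RT}.
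\end{Rem}

\section{Comments}
\label{Comm}

The negative results of this article hold for graded and ungraded theories alike, whereas the construction in section \ref{SecFT} depends on the grading. This is unavoidable for that construction, since $Z(S^1\times F)$ is the superdimension of $Z(F)$, and our theories vanish on all connected manifolds with $b_1>0$. We have not determined whether the invariants $v_j$ also come from ungraded theories in characteristic zero. In characteristic $p$, Theorem \ref{extend} does hold with ungraded spaces: replace $\Lambda$ by $k[t]/(t^p)$, with $\epsilon(1)=\epsilon(t^{p-1})=1$ and $\epsilon$ zero on the other powers of $t$. All multiplication operators in this algebra have trace zero, so the rest of the proof is unchanged.

The theories of Theorem \ref{exist} are defined on surfaces and cobordisms only, and we make no claim that they extend to manifolds with corners. It would be interesting to realize the same invariants of homology spheres by theories which keep the information carried by the LMO invariant when $b_1>0$, as one expects of the Rozansky--Witten theories in \cite{RW}.

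Finally, part 2) of Theorem \ref{casson} shows that, in positive characteristic and in the unitary case, a TQFT never determines the Rochlin invariant, and in particular never distinguishes all homology spheres. For a non-unitary theory in characteristic zero we have proved only that the partition function is not a non-constant function of $\lambda$, nor a finite type invariant involving $\lambda$. Whether a single theory of this kind can distinguish all homology spheres is left open.

\end{document}
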